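\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{T}{Theorem}[section]
\newtheorem{Cor}[T]{Corollary}
\newtheorem{TL}[T]{Lemma}
\newtheorem{Prop}[T]{Proposition}
\theoremstyle{definition}
\newtheorem{D}[T]{Definition}
\theoremstyle{remark}
\newtheorem{Ex}[T]{Example}
\newtheorem{remark}[T]{Remark}
\numberwithin{equation}{section}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\calo}{\mathcal O}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}

\title{A converse to the Riemann-Roch theorem for families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Grothendieck-Riemann-Roch theorem expresses certain integrals of Chern classes along the fibres of a smooth projective family through the cohomology of the fibres. We prove the converse, in every dimension and degree. A Chern integral which depends only on the variation of Hodge structure, or only on the relative Chow motive, is one of those given by Riemann-Roch. From this we obtain all universal relations between Chern integrals and Chern classes of Hodge bundles. In contrast with the case of Chern numbers, the blow-up formula does not single out the Riemann-Roch classes. The other classes which satisfy it are parametrized by the cusp forms for $\SL_2(\bb Z)$, and it is the Hecke operator $T_2$ that tells the two kinds apart.
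\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We start from the Riemann-Roch formula for the Hodge bundles. For a smooth projective morphism $f:X\to S$ of complex varieties, of relative dimension $n$, it reads
\begin{equation}\label{GRR}
\sum_q(-1)^q\ch_i(R^qf_*\Omega_f^p)=f_*\bigl(\ch(\Omega^p_f)\td(T_f)\bigr)_{n+i}.
\end{equation}
The right hand side is a \emph{Chern integral}, or generalized Miller-Morita-Mumford class. By this we mean a class $\kappa_c=f_*c(T_f)$, where $c$ is a polynomial of degree $n+i$ in the Chern classes. The left hand side only sees the cohomology of the fibres. The question of this article is whether there are further formulas of this kind: which Chern integrals can be recovered from the cohomology of the fibres, by any procedure at all? We show that they are exactly the linear combinations of the right hand sides of \eqref{GRR} (Theorem \ref{thm:main}). We then determine the ideal of all relations between Chern integrals and Chern classes of Hodge bundles (Theorem \ref{thm:relations}).

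The background is the program of Deligne \cite{Del}. It asks for a canonical isomorphism lifting the degree one part of Riemann-Roch, between a determinant of the cohomology and an intersection bundle in the sense of \cite{Elk}. Deligne treated curves, and higher dimensions are the subject of the work of Eriksson and Freixas i Montplet \cite{EF,EF2}. A basic step is Eriksson's functorial excess formula \cite{Er}, where a few compatibilities, together with the deformation to the normal cone, are shown to determine the isomorphism. Such results concern the uniqueness of the lifting of a given formula. Here we ask for the uniqueness of the formula itself, and in all degrees.

For $i=0$ the Chern integrals are Chern numbers and the answer is known. Kotschick and Schreieder \cite{KS}, extending \cite{Kot}, proved that the combinations of Chern numbers which are combinations of Hodge numbers are spanned by the numbers $\chi(\Omega^p)$. Likewise, the Todd genus is up to a scalar the only birationally invariant combination of Chern numbers (cf. \cite{Ros}). In degree zero it is enough to test on blow-ups and projective bundles. In families this is no longer so. Consider, for a family of surfaces with Chern roots $x,y$, the polynomial
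\begin{equation}\label{delta}
c=x^2y^2(x^2-y^2)^2(4x^2-y^2)(x^2-4y^2).
\end{equation}
Its integral is a non-zero characteristic class of degree $10$. It is invariant under blow-ups and vanishes on $\bb P^2$-bundles, like the integral of the Todd class, but is not proportional to it. The quotient $c/xy$ is the odd period polynomial of the cusp form $\Delta$. We prove that every cusp form gives such a class in every dimension $n\geq2$, and that these account for all the exceptions (Theorem \ref{thm:blowup}). To exclude them from the main theorem, we construct two families of surfaces with isomorphic motives on which their values differ by $T_2-1-2^{k-1}$, where $k$ is the weight.

Some of the ingredients have antecedents. The functional equation which expresses invariance under blow-ups is classical for multiplicative classes, see Weber \cite{Web}. Kontsevich, Pestun and Tschinkel \cite{KPT} related blow-ups to modular symbols and Hecke operators, for actions of finite abelian groups, and a related problem in two variables arises for valuations on lattice polygons \cite{FLR}. That the Bernoulli solution of the equation is the period function of the Eisenstein series is in Zagier \cite{Zag}. The use of the cohomology of $\SL_3(\bb Z)$ for equations in three variables follows Goncharov \cite{Gon}. The linear independence of Chern integrals is due to Ebert \cite{Eb}; we prove the variant with line bundles that we need.

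The article is organized as follows. Section \ref{sec:prelim} fixes notation, and Section \ref{sec:local} computes the effect of blow-ups and double covers on Chern integrals. The results are stated in Section \ref{sec:main}. Sections \ref{sec:surfaces}--\ref{sec:general} solve the blow-up equation, first for surfaces, then for threefolds and then in general. Section \ref{sec:covers} contains the construction with double covers and concludes the proofs. The facts on modular symbols that we use are collected in the appendix.

We finally point out two limits of the results. They are stated with rational coefficients. Also, the relations of Theorem \ref{thm:relations} are relations in cohomology. All but one of them hold in the Chow ring, and whether the last one does is an open question of Esnault (cf. \cite{EV}), which we do not settle.

\section{Preliminaries and conventions}\label{sec:prelim}

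Varieties are over $\bb C$. Cohomology, Chow groups and motives have rational coefficients. A \emph{family of dimension $n$} is a smooth projective morphism $f:X\to S$ whose fibres have pure dimension $n$, with $S$ smooth, connected and quasi-projective. The fibres are not required to be connected. A \emph{blow-up} is always along a closed subfamily, and $\bb P(V)$ is the bundle of lines in $V$.

We write $h(X)$ for the relative Chow motive over $S$ (cf. \cite{DM}) and $\bb L$ for the Lefschetz motive. If $V$ has rank $r$ on $Z$, then $h(\bb P(V))=\bigoplus_{j=0}^{r-1}h(Z)\otimes\bb L^j$. Blowing up $Z$ in codimension $r$ adds $\bigoplus_{j=1}^{r-1}h(Z)\otimes\bb L^j$ to the motive. If the quotient of $X$ by an involution is again a family, its motive is the invariant part of $h(X)$. An isomorphism of motives induces isomorphisms of the variations of Hodge structure $R^kf_*\bb Q$.

\begin{D}
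Let $\mc C_{n,i}$ be the space of symmetric Laurent polynomials $\varphi$ over $\bb Q$ in $x_1,\dots,x_n$, homogeneous of degree $i$, such that $c=x_1\cdots x_n\varphi$ is a polynomial. We call $\varphi$ the \emph{symbol} of $c$. For a family of dimension $n$ we put
$$\kappa_\varphi(X)=f_*c(T_f)\in H^{2i}(S),$$
where $c$ is evaluated on the Chern roots of $T_f$. For $\psi\in\mc C_{m,i}$ we write $\psi^{[n]}=\sum_{|J|=m}\psi(x_J)\in\mc C_{n,i}$, where $J$ runs over subsets of $\{1,\dots,n\}$.
\end{D}

Put $\eta(x)=\frac12\coth\frac x2=\sum b_jx^j$. The sum is over odd $j\geq-1$, and $b_j=B_{j+1}/(j+1)!$ is never zero. Let $\theta_{m,i}$ be the part of degree $i$ of $\eta(x_1)\cdots\eta(x_m)$. The symbols of the classes $\ch(\Omega^p)\td(T)$ have the generating function
$$\prod_{j=1}^n\frac{1+te^{-x_j}}{1-e^{-x_j}}=\prod_{j=1}^n\Bigl((1+t)\eta(x_j)+\frac{1-t}2\Bigr).$$
So the space $\mc R_{n,i}\subset\mc C_{n,i}$ spanned by the symbols of the right hand sides of \eqref{GRR} is also spanned by the $\theta_{m,i}^{[n]}$, $0\le m\le n$. The symbol of the Todd class is $\tau_{n,i}=\sum_m2^{m-n}\theta^{[n]}_{m,i}$.

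For a function $\varphi(x,y,z)$, where $z$ stands for any further variables, we set
$$\delta\varphi(x,y,z)=\varphi(x,y-x,z)+\varphi(x-y,y,z)-\varphi(x,y,z).$$
The addition formula for $\coth$ says that $\delta(\eta(x)\eta(y))=-\frac14$. Hence
\begin{equation}\label{deltatheta}
\delta\theta_{m+2,i}=-\tfrac14\theta_{m,i}.
\end{equation}

\begin{D}
We denote by $\mc P_i$ the space of homogeneous polynomials $P\in\bb Q[x,y]$ of degree $i$ which are symmetric, odd in each variable and satisfy $\delta P=0$. For $P\in\mc P_i$ we abbreviate $\kappa_{P^{[n]}}$ to $\kappa_P$. It is zero for families of dimension $0$ and $1$.
\end{D}

This is the space of odd period polynomials. By the Eichler-Shimura theorem, recalled in the appendix, $\mc P_i\otimes\bb C$ is isomorphic to the space $S_{i+2}$ of cusp forms of weight $i+2$ for $\SL_2(\bb Z)$. The Hecke operator $T_2$ acts by
\begin{equation}\label{T2}
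T_2P=P(2x,y)+P(x,2y)+P(2x,y-x)+P(x-y,2y).
\end{equation}

\begin{TL}\label{lem:mod2}
If $P\in\mc P_i$ is non-zero, then $T_2P\neq(1+2^{i+1})P$.
\end{TL}
\begin{proof}
Scale $P$ to have coprime integer coefficients. As $xy$ divides $P$, each term of \eqref{T2} is divisible by $2$, while $(1+2^{i+1})P$ is not.
\end{proof}

We use two standard facts on the moduli of curves. For fixed $a\geq0$ and large $g$, the class $\kappa_a$ is non-zero in the cohomology of $\mc M_g$ (\cite{Mil,Mor}). In a range of degrees which grows with $g$, the cohomology of $\mc M_{g,2}$ is a polynomial ring on $\psi_1,\psi_2$ over that of $\mc M_g$ (\cite{Loo}). Non-zero classes stay non-zero on finite covers, so level structures turn these into statements on families.

\section{Blow-ups and double covers}\label{sec:local}

The formulas of this section all come from the following computation, which holds in the Chow ring.

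\begin{TL}\label{lem:elementary}
Let $j:E\to M$ be a smooth divisor in a smooth variety, and put $\epsilon=c_1(\calo_E(E))$. Let $0\to V\to V'\to j_*G\to0$ be exact, with $V,V'$ vector bundles of rank $n$ on $M$ and $G$ a vector bundle on $E$. Denote by $g$ the Chern roots of $G$, and by $k$ those of the kernel of $V'|_E\to G$. Then for every symmetric polynomial $c$ in $n$ variables
$$c(V')-c(V)=j_*\Bigl(\frac{c(g,k)-c(g-\epsilon,k)}{\epsilon}\Bigr),$$
where the division is that of polynomials.
\end{TL}
\begin{proof}
Restricting to $E$ gives the exact sequence $0\to G(-E)\to V|_E\to V'|_E\to G\to0$. So $V'|_E$ has the roots $(g,k)$ and $V|_E$ has the roots $(g-\epsilon,k)$. By the projection formula, the identity for $c$ and $c'$ implies the identity for $cc'$. It therefore suffices to treat the power sums. For these it is the formula $\ch(j_*G)=j_*(\ch(G)(1-e^{-\epsilon})/\epsilon)$.
\end{proof}

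\begin{Prop}\label{prop:formulas}
Let $\varphi\in\mc C_{n,i}$ be the symbol of $c$. Let $g:Z\to S$ be a family, $z$ the Chern roots of $T_g$ and $\Pi z$ their product.
\begin{enumerate}
\item[(a)] If $V$ is a vector bundle on $Z$ with roots $y_1,\dots,y_r$ and $\bb P(V)$ has dimension $n$, then
$$\kappa_\varphi(\bb P(V))=g_*\Bigl(\Pi z\sum_l\varphi\bigl((y_j-y_l)_{j\neq l},z\bigr)\Bigr).$$
\item[(b)] If $\widetilde X$ is the blow-up of $X$ along $Z$, and the normal bundle has roots $y_1,\dots,y_r$, then
$$\kappa_\varphi(\widetilde X)-\kappa_\varphi(X)=g_*\Bigl(\Pi z\Bigl[\sum_l\varphi\bigl(y_l,(y_j-y_l)_{j\neq l},z\bigr)-\varphi(y,z)\Bigr]\Bigr).$$
For $r=2$ the bracket is $\delta\varphi(y_1,y_2,z)$.
\item[(c)] If $X\to X'$ is a double cover of families with ramification divisor $Z$, and $\epsilon=c_1(\calo_Z(Z))$, then
$$2\kappa_\varphi(X')-\kappa_\varphi(X)=g_*\Bigl(\frac{c(2\epsilon,z)-c(\epsilon,z)}\epsilon\Bigr).$$
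\end{enumerate}
In each case the expression under $g_*$ is a polynomial.
\end{Prop}
\begin{proof}
The direct image along $\bb P(V)\to Z$ sends a polynomial $F$ in $c_1(\calo(-1))$ to the polynomial $\sum_lF(y_l)/\prod_{j\neq l}(y_j-y_l)$. This gives (a).

For (b), let $\pi$ be the blow-up map and $j:E\to\widetilde X$ the exceptional divisor. The cokernel of $T_{\widetilde X/S}\to\pi^*T_{X/S}$ is $j_*G$, where $G=\pi^*N/\calo(-1)$ is the excess bundle (\cite{Ful}, Lemma 15.4). Apply Lemma \ref{lem:elementary} and push forward along $E\to Z$. The result is
$$\sum_l\frac{c(y_l,(y_j-y_l)_{j\neq l},z)-c(y,z)}{y_l\prod_{j\neq l}(y_j-y_l)}.$$
This is the stated expression, because $\sum_l y_l^{-1}\prod_{j\neq l}(y_j-y_l)^{-1}=(y_1\cdots y_r)^{-1}$.

For (c), apply the lemma to the differential of the cover, whose cokernel is $\calo_Z(2Z)$.
\end{proof}

To pass from identities between classes to identities between polynomials, we need a sufficient supply of families.

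\begin{TL}\label{lem:enough}
Let $m,i\geq0$, and let $Q(x,y,z_1,\dots,z_m)$ be a homogeneous polynomial of degree $m+i$, symmetric in the $z_j$. Suppose that $g_*Q(c_1(L),c_1(L'),T_g)=0$ in $H^{2i}(S)$, for all families $g:Z\to S$ of dimension $m$ and all line bundles $L,L'$ on $Z$. Then $Q=0$.
\end{TL}
\begin{proof}
To a datum $\mc D=(g,L,L',\xi)$ with $\xi\in H_{2i}(S)$, attach
$$[\mc D]=\Bigl\langle\xi,\ g_*\Bigl(e^{uc_1(L)+vc_1(L')}\prod_{j=1}^m(a_0+a_1z_j+a_2z_j^2+\cdots)\Bigr)\Bigr\rangle\in\bb Q[u,v,a_0,a_1,\dots].$$
Give $u,v$ weight $1$ and $a_l$ weight $l$. Then $[\mc D]$ has degree $m$ in the $a_l$ and weight $m+i$. Up to factorials, its coefficients are the values on $\mc D$ of a basis of the space of polynomials $Q$. So we have to show that the $[\mc D]$ span every monomial whose weight is at least its degree in the $a_l$.

Such a monomial is a product of factors of the form $u$, $v$, $a_0u$, $a_0v$ and $a_0^{d-1}a_l$ with $l\geq d\geq1$. Also $[\mc D\times\mc D']=[\mc D][\mc D']$. By induction on the exponent of $a_0$, it is enough to realize a non-zero multiple of each factor, modulo monomials with a lower power of $a_0$.

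For $u$ and $v$, take the identity of $\bb P^1$ with $\calo(1)$. For $a_0u$ and $a_0v$, take an elliptic curve over a point with a line bundle of degree one. For $a_0^{d-1}a_l$, take $L,L'$ trivial. We then need a family of dimension $d$ on which the $l$-th power sum $s_l$ of the Chern roots has a non-zero integral. For $d=1$ this is the non-vanishing of $\kappa_{l-1}$.

Let $d\geq2$. On $\bb P(\calo^e\oplus M)$, with $M$ a line bundle, put $h=c_1(\calo(1))$ and $x=c_1(M)$. Then $s_l=eh^l+(h+x)^l$ and $h^e(h+x)=0$, so the integral of $s_l$ is
$$\Bigl(e(-1)^{l-e}+\binom{l-1}{e-1}\Bigr)x^{l-e}.$$
If $l\neq d+1$, the coefficient is positive for $e=d$, and we take $M=\calo(1)$ on $\bb P^{l-d}$. If $l=d+1$, the coefficient is positive for $e=d-1$. We then take $M=\calo(1,1)$ on $\bb P^1\times\bb P^1$ and regard the total space as a family over the second factor.
\end{proof}

\section{Formulation of the main theorem}\label{sec:main}

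We can now state the converse to Riemann-Roch.

\begin{T}\label{thm:main}
Let $n\geq1$, $i\geq0$ and $\varphi\in\mc C_{n,i}$. The following conditions are equivalent.
\begin{enumerate}
\item[(a)] \textsc{Riemann-Roch:} $\varphi\in\mc R_{n,i}$.
\item[(b)] \textsc{Hodge invariance:} $\kappa_\varphi(X)=\kappa_\varphi(X')$ whenever $f:X\to S$ and $f':X'\to S$ are families of dimension $n$ such that $R^kf_*\bb Q\simeq R^kf'_*\bb Q$, as variations of Hodge structure, for all $k$.
\item[(c)] \textsc{Motivic invariance:} $\kappa_\varphi(X)=\kappa_\varphi(X')$ whenever $X$ and $X'$ are families of dimension $n$ over the same base with $h(X)\simeq h(X')$.
\end{enumerate}
\end{T}

Write $\gamma_i^{p,q}=\ch_i(R^qf_*\Omega^p_f)$, and let $\rho^p_i\in\mc R_{n,i}$ be the symbol of the right hand side of \eqref{GRR}.

\begin{T}\label{thm:relations}
Fix $n\geq1$, and consider polynomials in the classes $\gamma_i^{p,q}$ and $\kappa_\varphi$ of positive degree, with $\kappa_\varphi$ linear in $\varphi$. The ideal of those which vanish in $H^*(S)$ for every family of dimension $n$ is generated by the following relations.
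\begin{enumerate}
\item[(1)] \textsc{Riemann-Roch:} $\sum_q(-1)^q\gamma_i^{p,q}=\kappa_{\rho^p_i}$.
\item[(2)] \textsc{Serre duality:} $\gamma_i^{p,q}=(-1)^i\gamma_i^{n-p,n-q}$.
\item[(3)] \textsc{Hodge symmetry:} $\gamma_i^{p,q}=(-1)^i\gamma_i^{q,p}$.
\item[(4)] \textsc{Flatness:} $\sum_{p+q=k}\gamma_i^{p,q}=0$.
\end{enumerate}
\end{T}

Relation (3) follows from (2) and the hard Lefschetz theorem, and (4) from the existence of the Gauss-Manin connection. It is (4) which is not known in the Chow ring. The proofs of both theorems go through a description of the classes which behave well under blow-ups.

\begin{T}\label{thm:blowup}
Let $n\geq2$, $i\geq0$ and $\varphi\in\mc C_{n,i}$.
\begin{enumerate}
\item[(a)] For $P\in\mc P_i$, the blow-up $\widetilde X$ of $X$ along $Z$ in codimension $r$, and a vector bundle $V$ of rank $r$ on $Z$, we have
$$\kappa_P(\widetilde X)=\kappa_P(X)+(r-1)\kappa_P(Z),\qquad\kappa_P(\bb P(V))=r\,\kappa_P(Z).$$
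\item[(b)] The difference $\kappa_\varphi(\widetilde X)-\kappa_\varphi(X)$ depends only on the centre $Z\to S$, for all blow-ups of families of dimension $n$, if and only if $\varphi\in\mc R_{n,i}\oplus\mc P_i^{[n]}$.
\item[(c)] The class $\kappa_\varphi$ is invariant under all blow-ups if and only if $\varphi\in\bb Q\tau_{n,i}\oplus\mc P_i^{[n]}$ when $n=2,3$, and if and only if $\varphi\in\bb Q\tau_{n,i}$ when $n\geq4$.
\end{enumerate}
\end{T}

In degree one, which is the case of Deligne's program, we have $\mc P_1=0$. The intersection bundle attached to $\varphi\in\mc C_{n,1}$ has first Chern class $\kappa_\varphi$, and we obtain:

\begin{Cor}
Let $n\geq2$ and $\varphi\in\mc C_{n,1}$. If the class in $\operatorname{Pic}(S)_{\bb Q}$ of the intersection bundle of $\varphi$ depends only on $h(X)$, it is a fixed rational combination of the $\det Rf_*\Omega^p_f$. If it is invariant under blow-ups, it is a fixed rational multiple of $\det Rf_*\calo_X$.
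\end{Cor}
\begin{proof}
Apply Theorems \ref{thm:main} and \ref{thm:blowup} (c), and then \eqref{GRR} in the Chow ring.
\end{proof}

\begin{remark}
For $n=2$ the polynomial $xyP$ is a polynomial in the Pontryagin classes, and by (a) its integral vanishes on $\bb P^2$-bundles. So in degree $24$ the $L$-class does not span the Pontryagin classes with this property. This corrects a statement in Section 2 of the arXiv version of \cite{Eb}, which we do not use.
\end{remark}

\section{The case of surfaces}\label{sec:surfaces}

In view of Proposition \ref{prop:formulas} (b), we want to find the symbols $\varphi$ for which $\delta\varphi$ is independent of the first two variables. We first reduce to odd symbols, by an argument which only involves two variables at a time.

\begin{D}
Let $W_{m,i}\subset\mc C_{m,i}$ consist of the symbols $\psi$ which are odd in every variable and for which, if $m\geq2$, $\delta\psi$ is independent of the first two variables.
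\end{D}

By \eqref{deltatheta}, $\theta_{m,i}\in W_{m,i}$. It spans $W_{m,i}$ for $m=0,1$.

\begin{TL}\label{lem:parity}
Let $n\geq2$ and $\varphi\in\mc C_{n,i}$. Then $\delta\varphi$ is independent of the first two variables if and only if $\varphi=\sum_{m=0}^n\varphi_m^{[n]}$ with $\varphi_m\in W_{m,i}$. In this case, $\delta\varphi=0$ if and only if $\delta\varphi_{m+2}=-\varphi_m$ for $0\leq m\leq n-2$.
\end{TL}
\begin{proof}
Suppose $\delta\varphi$ is independent of $x,y$, and omit the other variables. Put $\sigma(x,y)=\varphi(x,y)+\varphi(-x,y)$. By the symmetry of $\varphi$,
$$0=\delta\varphi(x+y,y)-\delta\varphi(-x,y)=\sigma(x,y)-\sigma(x+y,y).$$
A rational function which is periodic in $x$ is independent of $x$. So every exponent occurring in $\varphi$ is odd or zero, and $\varphi=\sum\varphi_m^{[n]}$ with $\varphi_m$ odd in every variable.

For any $\varphi$ of this form, consider the terms $\varphi_m(x_J)$ where $J$ contains exactly one of $1,2$. Their contributions to $\delta\varphi$ cancel in pairs, since $\varphi_m$ is odd. What remains is
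$$\delta\varphi=\sum_{K\subset\{3,\dots,n\}}\bigl(\varphi_{|K|}(x_K)+\delta\varphi_{|K|+2}(x_1,x_2,x_K)\bigr).$$
The summands have different parities in $x_3,\dots,x_n$, and both assertions follow.
\end{proof}

\begin{Prop}\label{prop:two}
We have $W_{2,i}=\bb Q\theta_{2,i}\oplus\mc P_i$.
\end{Prop}
\begin{proof}
Both sides vanish unless $i$ is even and at least $-2$. For $i=-2$ and $i=0$, the only odd symbols are the multiples of $1/xy$ and of $x/y+y/x$. Let $i>0$. The polar part of an element of $W_{2,i}$ is a multiple of $x^{i+1}/y+y^{i+1}/x$, and that of $\theta_{2,i}$ is non-zero. After subtracting a multiple of $\theta_{2,i}$ we are left with a polynomial $P$. As $\delta P$ is constant and homogeneous of positive degree, it is zero.
\end{proof}

We note two identities for later use. The first is
\begin{equation}\label{minus3}
\delta(x/y+y/x)=-3.
\end{equation}
For the second, put $a=2\eta(x)$ and $b=2\eta(y)$, so that $2\eta(2x)=(a^2+1)/2a$ and $2\eta(y-x)=(ab-1)/(a-b)$. Substituting these shows that $F=\eta(x)\eta(y)$ satisfies $T_2F-F(x,y)-2F(2x,2y)=-\frac14$, with $T_2$ as in \eqref{T2}. Hence
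\begin{equation}\label{eisenstein}
T_2\theta_{2,w}=(1+2^{w+1})\theta_{2,w}\qquad(w>0).
\end{equation}

\section{The case of threefolds}\label{sec:threefolds}

In three variables there are no further odd solutions. We use the notation of the appendix.

\begin{Prop}\label{prop:three}
For all $i$ we have $W_{3,i}=\bb Q\theta_{3,i}$.
\end{Prop}
\begin{proof}
Both sides vanish unless $i$ is odd and at least $-3$, and the case $i=-3$ is clear. Let $i\geq-1$. For $\varphi\in W_{3,i}$, the function $\delta\varphi$ is a multiple of $z^i$, and $\delta\theta_{3,i}$ is a non-zero multiple of $z^i$. So it suffices to show that
$$Z=\{\varphi\in W_{3,i}:\delta\varphi=0\}$$
is zero. Put $w=i+1$. For $\varphi\in Z$, consider the residue $r(y,z)=(x\varphi)|_{x=0}$. It lies in $W_{2,w}$ and satisfies $\delta r=0$. Let $R\subset W_{2,w}$ be the space of these residues. If $R=0$, then by symmetry the elements of $Z$ are polynomials, and they vanish by Lemma \ref{lem:SL3}. For $w=0$ we have $R=0$ by \eqref{minus3}. So let $w>0$.

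\emph{Step 1: the coefficient $\beta(r)$ of $yz^{w-1}$ vanishes for $r\in R$.} The coefficient of $z^i$ in $\varphi$ is $\beta(r)(x/y+y/x)$. It is annihilated by $\delta$, so $\beta(r)=0$ by \eqref{minus3}.

\emph{Step 2: $R$ is stable under all $T_p$.} Let $\varphi\in Z$ have residue $r$. Let $\Lambda\subset\bb Q^3$ be a lattice, $H$ a rational plane, and $\ell$ a linear form with kernel $H$ and $\ell(\Lambda)=\bb Z$. Orient $H$ so that a vector with $\ell>0$, followed by a positive basis of $H$, is a positive basis of $\bb Q^3$. We claim that for every $s\in\St(\bb Q^3)$ the function $\ell\mu^\varphi_\Lambda(s)$ has no pole along $H$, and that
\begin{equation}\label{residue}
\bigl(\ell\,\mu^\varphi_\Lambda(s)\bigr)\big|_H=\mu^r_{\Lambda\cap H}(\partial_Hs).
\end{equation}
By linearity we can take $s=[e_1,e_2,e_3]$ for a basis of $\Lambda$. If $H$ is not spanned by two of the $e_j$, both sides are zero. Otherwise we can reorder the basis and change a sign, so that $H=\langle e_2,e_3\rangle$ and $\ell$ is the first coordinate. Then \eqref{residue} is the definition of $r$.

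Now consider $\varphi|p=\sum_\Lambda\mu^\varphi_\Lambda(s_0)$, where $s_0$ is the standard apartment and $\Lambda$ runs over the sublattices of index $p$ in $\bb Z^3$. It is symmetric, odd in each variable, homogeneous of degree $i$ and annihilated by $\delta$. Its poles lie on rational planes. By \eqref{residue} they are simple and lie on the coordinate planes. So $\varphi|p\in Z$.

We compute its residue along $H=\{x=0\}$. The lattice $p\bb Z\times\bb Z^2$ has $\ell=x/p$ and contributes $pr$. The other lattices have $\ell=x$ and meet $H$ in a sublattice of index $p$ of $\bb Z^2$, and each such sublattice occurs $p$ times. The residue is therefore $pr+p(r|p)$. Thus $T_pr=p^w(r|p)$ lies in $R$.

\emph{Step 3: $R=0$.} The space $R\cap\mc P_w$ is stable under all $T_p$. If it were non-zero, its complexification would contain the odd period polynomial of a cuspidal eigenform $F$ of weight $k=w+2$. The value of $\beta$ on this polynomial is a non-zero multiple of $L(F,k-2)$. Since $k\geq12$, the Euler product converges absolutely at $k-2$, so this value is not zero. This contradicts Step 1, and so $R\cap\mc P_w=0$.

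Write $r\in R$ as $a\theta_{2,w}+P$, with $P\in\mc P_w$. By \eqref{eisenstein},
$$(T_2-1-2^{w+1})P=(T_2-1-2^{w+1})r\in R\cap\mc P_w=0.$$
So $P=0$ by Lemma \ref{lem:mod2}. Finally $0=\beta(r)=ab_1b_{w-1}$ gives $a=0$.
\end{proof}

\section{General blow-up formulas}\label{sec:general}

\begin{Prop}\label{prop:general}
For $m\neq2$ we have $W_{m,i}=\bb Q\theta_{m,i}$. Consequently, for $n\geq 2$ and $\varphi\in\mc C_{n,i}$, the function $\delta\varphi$ is independent of the first two variables if and only if $\varphi\in\mc R_{n,i}\oplus\mc P_i^{[n]}$.
\end{Prop}
\begin{proof}
Only $m\geq4$ remains. Let $\psi\in W_{m,i}$, and write the coefficient of $x_1^{j_1}\cdots x_m^{j_m}$ as $\lambda(j_1,\dots,j_m)b_{j_1}\cdots b_{j_m}$. The coefficient in $\psi$ of a monomial in $x_4,\dots,x_m$ lies in some $W_{3,i'}$. By Proposition \ref{prop:three} and symmetry, $\lambda$ does not change if three of the indices are altered while their sum is kept. Such moves lead from any tuple to $(-1,\dots,-1,i+m-1)$, so $\lambda$ is constant. The second statement follows from Lemma \ref{lem:parity} and Proposition \ref{prop:two}.
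\end{proof}

We test symbols on the following model blow-ups. Let $g:Z\to S$ have dimension $n-2$, and let $L,L'$ be line bundles on $Z$. Let $X_{L,L'}=\bb P(L\oplus L'\oplus\calo)$, and let $\widetilde X_{L,L'}$ be its blow-up along the section $\bb P(\calo)$, whose normal bundle is $L\oplus L'$. Then
\begin{equation}\label{model}
\kappa_\varphi(\widetilde X_{L,L'})-\kappa_\varphi(X_{L,L'})=g_*\bigl(\Pi z\cdot\delta\varphi(c_1(L),c_1(L'),z)\bigr).
\end{equation}

\begin{TL}\label{lem:model}
Let $n\geq 2$, $i\geq0$ and $\varphi\in\mc C_{n,i}$. If \eqref{model} always vanishes, then $\delta\varphi=0$. If it is always independent of $L$ and $L'$, then $\varphi\in\mc R_{n,i}\oplus\mc P_i^{[n]}$.
\end{TL}
\begin{proof}
Put $Q=\Pi z\cdot\delta\varphi$. In the first case apply Lemma \ref{lem:enough} to $Q$. In the second, apply it to $Q(x,y,z)-Q(0,0,z)$ and use Proposition \ref{prop:general}.
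\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blowup}]
(a) Insert $\varphi=P^{[n]}$ in Proposition \ref{prop:formulas} (a) and (b), and sort the terms by the arguments of $P$.

The terms with two arguments among the $z$ give $r\kappa_P(Z)$ for the projective bundle and $(r-1)\kappa_P(Z)$ for the blow-up. The terms with one such argument cancel, since $P(y_j-y_l,z)=-P(y_l-y_j,z)$. Next, a triple $\{j,k,l\}$ contributes three terms in the differences of $y_j,y_k,y_l$. With $a=y_j-y_l$ and $b=y_k-y_l$, their sum is
$$P(a,b)+P(-a,b-a)+P(a-b,-b)=-\delta P(a,b)=0.$$
For the blow-up there remain the terms $\delta P(y_j,y_l)$, which vanish as well.

(b) The condition is necessary by Lemma \ref{lem:model}. It is sufficient by (a), by \eqref{GRR} and by the formula for the cohomology of a blow-up.

(c) If $\kappa_\varphi$ is invariant, then $\delta\varphi=0$ by Lemma \ref{lem:model}. In the notation of Lemma \ref{lem:parity}, we have $\varphi_m=a_m\theta_{m,i}$ for $m\neq2$, and $\varphi_2=a_2\theta_{2,i}+P$. By \eqref{deltatheta}, the conditions $\delta\varphi_{m+2}=-\varphi_m$ say two things. First, $a_{m+2}=4a_m$ whenever $m\leq n-2$ and $\theta_{m,i}\neq0$. Second, $P=0$ if $n\geq4$. The first condition means that $\varphi-P^{[n]}$ is a multiple of $\tau_{n,i}$.

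Conversely, the Todd class is invariant by \eqref{GRR}, since a blow-up does not change $Rf_*\calo$. For $n\leq3$ the centre has dimension at most one, so $\kappa_P$ is invariant by (a).
\end{proof}

\section{Double covers and the converse theorem}\label{sec:covers}

It remains to show that the classes of cusp forms are not determined by the motive.

\begin{Prop}\label{prop:hecke}
For every $i$ there are families of surfaces $X_1,X_2$ over the same base such that $h(X_1)\simeq h(X_2)$ and $\kappa_P(X_1)\neq\kappa_P(X_2)$ for all non-zero $P\in\mc P_i$.
\end{Prop}
\begin{proof}
Take $g$ large, and consider the double covers of curves of genus $g$ which are branched at exactly two marked points. With a level structure, they form a double cover $C\to D$ of families of curves, over a base $B$ which is finite and surjective over $\mc M_{g,2}$. Let $x_1,x_2$ be the first Chern classes of $T_{C/B}$ along the two ramification sections. Then $x_j=-\psi_j/2$, so
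$$\Psi_a=x_1^a+x_2^a\neq0\quad\text{in }H^{2a}(B),\qquad0\leq a\leq i.$$
Put $S=B\times B$. We use the same letters for the pullbacks along the first projection, and $C',D',\Psi'_a$ for those along the second.

The product of the two involutions acts on $C\times_SC'$ with four fixed sections. Let $M$ be the blow-up along these. The involution lifts to $M$ and its fixed locus is the exceptional divisor, so the quotient $Y$ is a family. Set
\begin{align*}
X_1&=Y\sqcup(D\times_SC')\sqcup(C\times_SD'),\\
X_2&=M\sqcup(D\times_SD')\sqcup(D\times_SD').
\end{align*}
Write $h(C)=h(D)\oplus A$ and $h(C')=h(D')\oplus A'$, where $A,A'$ are the anti-invariant parts. Then $h(Y)=h(D\times_SD')\oplus(A\otimes A')\oplus\bb L^{\oplus4}$. So the motives of $X_1$ and $X_2$ are both isomorphic to
$$h(D\times_SD')^{\oplus3}\oplus(A\otimes h(D'))\oplus(h(D)\otimes A')\oplus(A\otimes A')\oplus\bb L^{\oplus4}.$$

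We now compute $\kappa_P$. For a polynomial $F=\sum F_{ab}x^ay^b$ put $\langle F\rangle=\sum F_{ab}\Psi_a\Psi'_b$. This is the sum of the values of $F$ on the Chern roots along the four fixed sections. By Theorem \ref{thm:blowup} (a), $\kappa_P(M)=\kappa_P(C\times_SC')$. Apply Proposition \ref{prop:formulas} (c) to $M\to Y$ and integrate over the four exceptional $\bb P^1$-bundles. This gives
$$2\kappa_P(Y)-\kappa_P(M)=\bigl\langle2P(2x,y-x)+2P(x-y,2y)-P(x,y-x)-P(x-y,y)\bigr\rangle.$$
Since $\delta P=0$, we obtain
\begin{equation}\label{kappaY}
\kappa_P(Y)=\tfrac12\kappa_P(C\times_SC')+\bigl\langle P(2x,y-x)+P(x-y,2y)-\tfrac12P\bigr\rangle.
\end{equation}
For a family of curves let $k_a$ be the Chern integral with symbol $x^a$. If $P=\sum P_{ab}x^ay^b$, the value of $\kappa_P$ on a product of two such families is $\sum P_{ab}k_ak'_b$. By Proposition \ref{prop:formulas} (c),
$$2k_a(D)=k_a(C)+(2^{a+1}-1)\Psi_a,$$
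and likewise for $D'$. Substitute this and \eqref{kappaY} in $\kappa_P(X_1)-\kappa_P(X_2)$. All terms containing $k_a(C)$ or $k_b(C')$ cancel, and we are left with
$$\bigl\langle P(2x,y-x)+P(x-y,2y)-\tfrac12P\bigr\rangle-\tfrac12\sum P_{ab}(2^{a+1}-1)(2^{b+1}-1)\Psi_a\Psi'_b.$$
As $a+b=i$, the last term, with its sign, is $\langle P(2x,y)+P(x,2y)-(2^{i+1}+\frac12)P\rangle$. Therefore
\begin{equation}\label{defect}
\kappa_P(X_1)-\kappa_P(X_2)=\bigl\langle T_2P-(1+2^{i+1})P\bigr\rangle.
\end{equation}
The classes $\Psi_a\Psi'_{i-a}$ are non-zero and lie in different K\"unneth components. So \eqref{defect} is non-zero by Lemma \ref{lem:mod2}.
\end{proof}

\begin{Ex}
For the class \eqref{delta} we have $T_2P=-24P$, and \eqref{defect} equals $-2073\langle P\rangle=-3\cdot691\langle P\rangle$. Ramanujan's congruence thus appears in the failure of this class to be motivic.
\end{Ex}

\begin{proof}[Proof of Theorem \ref{thm:main}]
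The implication (a)$\Rightarrow$(b) is \eqref{GRR}, and (b)$\Rightarrow$(c) is clear. Assume (c).

Let first $n=1$, so that we can take $\varphi=x^i$. The family $\bb P(\calo\oplus\calo(1))$ over $\bb P^i$ has the same motive as $\bb P(\calo\oplus\calo)$, and its class is $(1+(-1)^i)c_1(\calo(1))^i$. Hence $i$ is odd or zero, and then $x^i\in\mc R_{1,i}$.

Let $n\geq2$. The motives of $X_{L,L'}$ and $\widetilde X_{L,L'}$ do not depend on $L,L'$. By Lemma \ref{lem:model}, $\varphi=\rho+P^{[n]}$ with $\rho\in\mc R_{n,i}$ and $P\in\mc P_i$. Since $\rho$ satisfies (c), so does $P^{[n]}$. The families $X_1\times(\bb P^1)^{n-2}$ and $X_2\times(\bb P^1)^{n-2}$ have isomorphic motives. By Theorem \ref{thm:blowup} (a), the values of $\kappa_P$ on them differ by $2^{n-2}(\kappa_P(X_1)-\kappa_P(X_2))$. So $P=0$ by Proposition \ref{prop:hecke}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relations}]
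We first treat a linear relation $\kappa_\varphi+\sum a_{pq}\gamma_i^{p,q}=0$. It shows that $\varphi$ satisfies condition (b) of Theorem \ref{thm:main}, so $\varphi\in\mc R_{n,i}$. Using (1) we can thus assume $\varphi=0$.

For a family $X$ and $\xi\in H_{2i}(S)$, put
$$H(X,\xi)=\sum\langle\xi,\gamma_i^{p,q}\rangle s^pt^q.$$
Let $\mc H$ be the space of all polynomials, of degree at most $n$ in each of $s,t$, whose coefficients satisfy (2), (3) and (4). We must show that the $H(X,\xi)$ span $\mc H$. Put $e=1$ if $i$ is odd and $e=2$ if $i$ is even. By (2), an element of $\mc H$ is determined by its homogeneous components of degree $k\leq n$. By (3) and (4), the component of degree $k$ is a combination of the polynomials
\begin{equation}\label{lowest}
(s-t)^e(s+t)^a(st)^b,\qquad e+a+2b=k.
\end{equation}
It is therefore enough to realize each of these as the lowest component of a combination of the $H(X,\xi)$.

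For odd $i$, the class $\gamma_i^{1,0}$ of a family of curves is a non-zero multiple of $\kappa_i$ (\cite{Mum}). So there is a family of curves with $H=s-t$. For even $i$, the product of two such families, in the odd degrees $1$ and $i-1$, has $H=(s-t)^2$. Taking the product with a fixed variety multiplies $H$ by its Hodge polynomial. Now $s+t$ is the difference of the Hodge polynomials of an elliptic curve and $\bb P^1$, and $st$ is that of $\bb P^1\times\bb P^1$ and $\bb P^2$. Adding $n-k$ factors $\bb P^1$, we obtain \eqref{lowest} times $(1+st)^{n-k}$, as required.

Thus the classes $y_\alpha$ in a homogeneous basis modulo (1)--(4) are linearly independent on families. Suppose that a polynomial $F$ of degree $d\geq1$ in the $y_\alpha$ vanishes on all families. Take families $X^{(j)}\to S_j$ and homology classes $\xi_j$ of positive degree on $S_j$, for $1\leq j\leq d$. Let $X$ be the disjoint union of their pullbacks to $\prod S_j$. Then $y_\alpha(X)=\sum_j\mathrm{pr}_j^*y_\alpha(X^{(j)})$. Pairing $F(X)$ with $\xi_1\times\dots\times\xi_d$ gives the polarization of the degree $d$ part of $F$, evaluated on the vectors $(\langle\xi_j,y_\alpha(X^{(j)})\rangle)_\alpha$. These vectors span, by linear independence. So the degree $d$ part of $F$ is zero, a contradiction.
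\end{proof}

\appendix
\section{Modular symbols}

Let $U$ be an oriented $\bb Q$-vector space of dimension $m=2$ or $3$. The Steinberg module $\St(U)$ is the top reduced homology of the Tits building of $U$. Every basis of $U$ defines an apartment class $[u_1,\dots,u_m]$, which is alternating in the $u_j$ and depends only on the lines they span. We use the presentation of Bykovski\u\i\ (\cite{Byk}, see also \cite{CP}, Theorem B). For any lattice $\Lambda\subset U$, the module $\St(U)$ is generated by the classes of the bases of $\Lambda$. The relations are the two properties just mentioned, together with
$$[e_1,e_2,\dots]=[e_1,e_1+e_2,\dots]+[e_1+e_2,e_2,\dots].$$

For $m=3$ and a plane $H\subset U$, restricting a cycle to the edges at the vertex $H$ gives a map $\partial_H:\St(U)\to\St(H)$. It sends $[u_1,u_2,u_3]$ to $[u_2,u_3]$ if $H=\langle u_2,u_3\rangle$, and to zero if no two of the $u_j$ span $H$.

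Let $\varphi$ be a rational function in $m$ variables which is symmetric, odd in each variable and satisfies $\delta\varphi=0$. These conditions are the above relations. So there is a unique linear map $\mu^\varphi_\Lambda$ from $\St(U)$ to the rational functions on $U$ such that
$$\mu^\varphi_\Lambda[e_1,\dots,e_m]=\operatorname{sgn}(e_1,\dots,e_m)\,\varphi(x_1,\dots,x_m)$$
for every basis of $\Lambda$. Here the $x_j$ are the dual coordinates and $\operatorname{sgn}$ is the orientation of the basis.

Take $U=\bb Q^m$, with standard apartment $s_0$. For a prime $p$ put
$$\varphi|p=\sum_{[\bb Z^m:\Lambda]=p}\mu^\varphi_\Lambda(s_0).$$
The map $\sum\mu^\varphi_\Lambda$ is $\GL_m(\bb Z)$-equivariant up to the sign of the determinant. Hence $\varphi|p$ is again symmetric, odd and annihilated by $\delta$. For $m=2$ and $\varphi$ homogeneous of degree $w$, we put $T_p\varphi=p^w(\varphi|p)$. For $p=2$ this is \eqref{T2}: two of the lattices are rectangular, and in the third $s_0=[2e_1,e_1+e_2]+[e_1+e_2,2e_2]$.

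\begin{T}[Eichler-Shimura, cf. \cite{Man}, \cite{KZ}]
Let $w>0$ be even. Send $F\in S_{w+2}$ to the part, odd in $x$, of
$$\int_0^{\sqrt{-1}\,\infty}F(\tau)(y\tau-x)^w\,d\tau.$$
This defines an isomorphism $S_{w+2}\to\mc P_w\otimes\bb C$, which carries the usual Hecke operators to the operators $T_p$ above.
\end{T}

In particular, the coefficient of $xy^{w-1}$ in the image of $F$ is a non-zero multiple of $L(F,w)$. The following is contained in the computation of the cohomology of $\SL_3(\bb Z)$ in \cite{BHHM}. We indicate the deduction.

\begin{TL}\label{lem:SL3}
A homogeneous polynomial $\varphi$ in three variables which is symmetric, odd in each variable and satisfies $\delta\varphi=0$ is zero.
\end{TL}
\begin{proof}
The degree $i$ of $\varphi$ is odd. Let $V$ be the representation of $\Gamma=\SL_3(\bb Z)$ on the polynomials of degree $i$, and let $Y$ be the five-dimensional orbifold $\Gamma\backslash\SL_3(\bb R)/\mathrm{SO}(3)$. Then $\mu^\varphi_{\bb Z^3}$ lies in $\operatorname{Hom}_\Gamma(\St,V)$. By the duality of Borel and Serre \cite{BS}, this space is $H^3(\Gamma,V^\vee)^\vee=H^2_c(Y,V)$.

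As $V$ is not self-dual, the interior cohomology of $Y$ vanishes (\cite{BW}, II.6.12, and \cite{BHHM}). So $H^2_c(Y,V)$ is a quotient of $H^1(\partial Y,V)$, where $\partial Y$ is the Borel-Serre boundary. By Kostant's theorem (cf. \cite{BHHM}, Sections 2--4), this group is built from the following pieces.
\begin{itemize}
\item The invariants of the diagonal subgroup of $\Gamma$ in the highest weight line of $V$. They vanish because $i$ is odd.
\item The groups $H^1(\GL_2(\bb Z),-)$ with coefficients in a character and in a twist of $\operatorname{Sym}^i$. The first vanishes because $H^1(\SL_2(\bb Z),\bb Q)=0$, and the second because $-1$ acts by $-1$.
\item The $\GL_2(\bb Z)$-invariants in two irreducible representations of dimension $i+2$. They vanish as well.
\end{itemize}
Hence $\mu^\varphi_{\bb Z^3}=0$, and so $\varphi=0$.
\end{proof}

\begin{thebibliography}{BHHM}

\bibitem[BHHM]{BHHM} J. Bajpai, G. Harder, I. Horozov and M. Moya Giusti, \emph{Boundary and Eisenstein cohomology of $\SL_3(\bb Z)$}, Math. Ann. 377 (2020); arXiv:1812.03734.

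\bibitem[BS]{BS} A. Borel and J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973).

\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[Byk]{Byk} V. A. Bykovski\u\i, \emph{Generating elements of the annihilating ideal for modular symbols}, Funct. Anal. Appl. 37 (2003).

\bibitem[CP]{CP} T. Church and A. Putman, \emph{The codimension-one cohomology of $\SL_n\bb Z$}, Geom. Topol. 21 (2017).

\bibitem[Del]{Del} P. Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. 67 (1987).

\bibitem[DM]{DM} C. Deninger and J. Murre, \emph{Motivic decomposition of abelian schemes and the Fourier transform}, J. Reine Angew. Math. 422 (1991).

\bibitem[Eb]{Eb} J. Ebert, \emph{Algebraic independence of generalized MMM-classes}, Algebr. Geom. Topol. 11 (2011); arXiv:0910.1030.

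\bibitem[Elk]{Elk} R. Elkik, \emph{Fibr\'es d'intersections et int\'egrales de classes de Chern}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem[Er]{Er} D. Eriksson, \emph{The excess formula in functorial form}, arXiv preprint, 2012.

\bibitem[EF1]{EF} D. Eriksson and G. Freixas i Montplet, \emph{Deligne-Riemann-Roch and intersection bundles}, J. \'Ec. polytech. Math. 11 (2024).

\bibitem[EF2]{EF2} D. Eriksson and G. Freixas i Montplet, \emph{The Deligne-Riemann-Roch isomorphism}, arXiv preprint, 2025.

\bibitem[EV]{EV} H. Esnault and E. Viehweg, \emph{Chern classes of Gau\ss-Manin bundles of weight 1 vanish}, $K$-Theory 26 (2002).

\bibitem[FLR]{FLR} A. Freyer, M. Ludwig and M. Rubey, \emph{Unimodular valuations beyond Ehrhart}, arXiv preprint, 2024.

\bibitem[Ful]{Ful} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Gon]{Gon} A. B. Goncharov, \emph{Multiple polylogarithms, cyclotomy and modular complexes}, Math. Res. Lett. 5 (1998).

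\bibitem[KZ]{KZ} W. Kohnen and D. Zagier, \emph{Modular forms with rational periods}, in: Modular forms (Durham, 1983), Horwood, 1984.

\bibitem[KPT]{KPT} M. Kontsevich, V. Pestun and Yu. Tschinkel, \emph{Equivariant birational geometry and modular symbols}, J. Eur. Math. Soc. 25 (2023).

\bibitem[Kot]{Kot} D. Kotschick, \emph{Topologically invariant Chern numbers of projective varieties}, Adv. Math. 229 (2012).

\bibitem[KS]{KS} D. Kotschick and S. Schreieder, \emph{The Hodge ring of K\"ahler manifolds}, Compos. Math. 149 (2013).

\bibitem[Loo]{Loo} E. Looijenga, \emph{Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel-Jacobi map}, J. Algebraic Geom. 5 (1996).

\bibitem[Man]{Man} Yu. I. Manin, \emph{Periods of parabolic forms and $p$-adic Hecke series}, Math. USSR-Sb. 21 (1973).

\bibitem[Mil]{Mil} E. Y. Miller, \emph{The homology of the mapping class group}, J. Differential Geom. 24 (1986).

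\bibitem[Mor]{Mor} S. Morita, \emph{Characteristic classes of surface bundles}, Invent. Math. 90 (1987).

\bibitem[Mum]{Mum} D. Mumford, \emph{Towards an enumerative geometry of the moduli space of curves}, in: Arithmetic and geometry II, Birkh\"auser, 1983.

\bibitem[Ros]{Ros} J. Rosenberg, \emph{An analogue of the Novikov conjecture in complex algebraic geometry}, Trans. Amer. Math. Soc. 360 (2008).

\bibitem[Web]{Web} A. Weber, \emph{Four paths from birational geometry to the elliptic genus}, arXiv:2505.19008.

\bibitem[Zag]{Zag} D. Zagier, \emph{Periods of modular forms and Jacobi theta functions}, Invent. Math. 104 (1991).

\end{thebibliography}

\end{document}
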